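\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{subsection}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Con}{\mathcal{C}}

\title{On the projections of invariant measures of geodesic flows on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that a measure, invariant under the geodesic flow of a closed surface and under reversal of velocities, is evenly spread over the surface. Must it be evenly spread over the directions as well? We prove that it must, unless the flow has zero Liouville entropy and the universal cover is foliated by minimising geodesics. When there is no such foliation, every even invariant distribution is determined by its projection.
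\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected surface with a smooth Riemannian metric. Its geodesic flow $\phi_t$ acts on the unit tangent bundle $\pi:SM\to M$ and preserves the Liouville probability measure $m$. A measure or distribution on $SM$ is called \textit{invariant} if it is preserved by $\phi_t$, and \textit{even} if it is preserved by $v\mapsto -v$. A probability measure $\mu$ on $SM$ has \textit{uniform projection} if
\[
\int_{SM} f\circ\pi\,d\mu=\frac{1}{area(M,g)}\int_M f\,dA_g\quad\text{for all}\quad f\in C^0(M).
\]

Even invariant measures with uniform projection arise as limits whenever closed geodesics, or real Laplace eigenfunctions, become equidistributed on $M$. To pass from equidistribution on $M$ to equidistribution on $SM$, one needs to answer the following question:
\begin{center}
\textit{Is $m$ the only even invariant probability measure with uniform projection?}
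\end{center}
For the problem of describing the invariant measures with uniform projection, see Han \cite{Han}, Problem 1. Evenness is a necessary restriction: on the unit sphere, $(1+P)m$ has uniform projection, where $P$ is the Clairaut integral.

In this paper, we answer the question for all metrics outside a degenerate class, which we describe explicitly.

\subsection{Known cases} Flaminio \cite{Fla} proved that even invariant distributions on a positively curved sphere are determined by their projections. Han (\cite{Han}, Theorem 1.1) proved that the answer is positive when the geodesic flow is ergodic. For bumpy metrics, Liu and Ures (\cite{LiuUre}, Theorem C) showed that the measures in question have full support, without identifying them. This was the key step of their proof of the smooth closing lemma for geodesic flows on surfaces.

On the other hand, the answer is negative on a flat torus, where one can use a single pair of opposite directions. It is also negative on every torus of revolution, although these may have conjugate points (see Appendix B).

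\subsection{Measures with uniform projection} We say that a geodesic of the universal cover $\widetilde M$ is \textit{minimising} if it is complete and realises the distance between any two of its points. Our first result shows that every counterexample shares two special features of the flat torus.

\begin{thm}\label{thm-measures}
Let $(M,g)$ be a closed connected Riemannian surface. If there is an even invariant probability measure with uniform projection other than $m$, then both of the following hold:
\begin{itemize}
\item[$i)$] $\widetilde M$ is foliated by minimising geodesics;
\item[$ii)$] the geodesic flow has zero entropy with respect to $m$.
\end{itemize}
\end{thm}

Thus the answer is positive for every metric on the sphere or the projective plane, and for every metric of positive Liouville entropy, ergodic or not. It is positive, whatever the entropy, as soon as one point of $\widetilde M$ lies on no minimising geodesic. It is also positive if $M$ contains a contractible closed geodesic, because a lift of that geodesic would be a closed transversal to the foliation in $i)$, and foliations of the plane have none.

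We stress that the theorem does not decide the question for metrics satisfying both $i)$ and $ii)$. On the torus this class contains the counterexamples mentioned above. We do not know whether it contains a counterexample of negative Euler characteristic.

\begin{cor}\label{cor-equi}
Assume that $i)$ or $ii)$ fails for $(M,g)$.
\begin{itemize}
\item[$a)$] Let $\varphi_j$ be real $L^2$-normalised Laplace eigenfunctions whose eigenvalues tend to infinity. If $\varphi_j^2\,dA_g$ converges weakly to the normalised area, then $m$ is the only semiclassical measure of the sequence.
\item[$b)$] Let $\gamma_i$ be unit speed closed geodesics of lengths $L_i$. If
\[
\lim_{k\to\infty}\frac{1}{L_1+\dots+L_k}\sum_{i=1}^k\int_0^{L_i}h(\dot\gamma_i(t))\,dt=\int_{SM}h\,dm
\]
holds whenever $h=f\circ\pi$ with $f\in C^0(M)$, then it holds for every even $h\in C^0(SM)$.
\end{itemize}
\end{cor}

In particular, for real eigenfunctions on these surfaces, quantum unique ergodicity on $M$ is equivalent to quantum unique ergodicity on $SM$.

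\subsection{Invariant distributions} Item $i)$ is a special case of a statement in which neither positivity nor the area measure plays a role.

\begin{thm}\label{thm-distributions}
Let $(M,g)$ be a closed connected Riemannian surface. If two different even invariant distributions on $SM$ have the same projection to $M$, then $\widetilde M$ is foliated by minimising geodesics. Moreover, $\chi(M)\leq 0$, and if $\chi(M)=0$ then the geodesic flow has zero topological entropy.
\end{thm}

This extends Flaminio's theorem to metrics on surfaces of every topological type, for instance to all those with a contractible closed geodesic. On such surfaces, every semiclassical measure of real eigenfunctions is determined by the limit of the densities $\varphi_j^2\,dA_g$. The exceptional case cannot be omitted in higher genus either: hyperbolic surfaces carry non-zero even invariant distributions with zero projection (see \cite{PSU14}).

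\subsection{Unique continuation} Assume that $M$ is oriented. A distribution on $SM$ is called \textit{holomorphic} if its Fourier modes of negative degree along the fibres vanish. Following Han, we reduce both theorems to the study of holomorphic invariant distributions.

It is classical that a smooth first integral is constant to infinite order along the stable manifold of a periodic orbit with a transverse homoclinic orbit. This is why such flows have no non-constant analytic first integrals (see \cite{Mos}). Our metrics are only smooth. Holomorphy along the fibres is not by itself a substitute for analyticity, since a non-zero holomorphic function can vanish to infinite order at a boundary point. The main new ingredient of this paper is that conjugate points rule out this behaviour.

\begin{prop}\label{prop-uc}
Let $u$ be a holomorphic invariant distribution, and let $v_0\in SM$ be such that $\pi(\phi_t v_0)$ is conjugate to $\pi(v_0)$ for some $t>0$. Then $u$ is smooth near $v_0$.

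Let $S\subset SM$ be a small surface through $v_0$, transverse to the fibres, and let $c\in\C$. If, at every point of $S$, the restriction of $u-c$ to the fibre vanishes to infinite order, then $u=c$ on $SM$.
\end{prop}

\subsection{Related work, and plan of the paper} The Fourier analysis we use goes back to Guillemin and Kazhdan \cite{GuiKaz}. Holomorphic invariant distributions were studied by Bohr, Lefeuvre and Paternain \cite{BLP}, to whom the wave front estimate in Lemma \ref{lemm-wf} is due. Liu and Ures \cite{LiuUre} combine that estimate with Han's construction to obtain a smooth first integral outside the support of the measure. We work instead on the set of geodesics with conjugate points, regardless of the support. The last step of the proof of Proposition \ref{prop-uc} is a length-area argument of the kind used for multivalent functions \cite{Hay}.

For generic metrics, closed geodesics that are equidistributed on $M$ were found by Li and Staffa \cite{LiSta}, and generic equidistribution on $SM$ is treated in \cite{Conf}. Corollary \ref{cor-equi} concerns a given metric and a given sequence.

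Section \ref{Sec-2} collects the basic properties of holomorphic invariant distributions. Section \ref{Sec-3} contains the proof of Proposition \ref{prop-uc}, which is applied to the invariant manifolds of a horseshoe in Section \ref{Sec-4}. The theorems and the corollary are proved in Section \ref{Sec-5}. The Appendix contains the choice of a convenient periodic orbit and the example of tori of revolution.

\section{Holomorphic invariant distributions}\label{Sec-2}

In Sections \ref{Sec-2}, \ref{Sec-3} and \ref{Sec-4}, $M$ is oriented, so that its tangent planes are complex lines. Functions on $SM$ are identified with distributions by means of $m$.

\subsection{Fourier modes} Let $X$ generate the geodesic flow, let $V$ generate the rotations $v\mapsto e^{i\theta}v$, and set $X_\perp=[X,V]$. These fields form a frame, with $[V,X_\perp]=X$ and $[X,X_\perp]=-KV$, where $K$ is the Gaussian curvature (see \cite{PSU}). Hence, if $\xi_t$ is a covector transported by the flow, the function $j(t)=\xi_t(V)$ satisfies
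\begin{equation}\label{eq-jacobi}
j'=\xi_t(X_\perp)\quad\text{and}\quad j''+Kj=0.
\end{equation}
We denote by $\Con$ the set of unit vectors whose complete geodesic contains a pair of conjugate points. It is open and invariant under the flow.

Every distribution on $SM$ is a sum of modes, $u=\sum_{k\in\mathbb Z}u_k$ with $Vu_k=iku_k$. The projection of $u$ vanishes if and only if $u_0=0$, and $u$ is even if and only if its odd modes vanish. The operators $\eta_\pm=(X\pm iX_\perp)/2$ change the degree by $\pm1$. Thus $u$ is invariant if and only if
\begin{equation}\label{eq-modes}
\eta_+u_{k-1}+\eta_-u_{k+1}=0\quad\text{for all}\quad k\in\mathbb Z.
\end{equation}
In isothermal coordinates, where $g=e^{2\lambda}|dz|^2$,
\begin{equation}\label{eq-dbar}
\eta_-(he^{ik\theta})=e^{-(k+1)\lambda}\,\partial_{\bar z}(he^{k\lambda})\,e^{i(k-1)\theta}.
\end{equation}

\begin{lemm}[\textit{cf.} \cite{Han}, Section 2]\label{lemm-half}
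Let $w$ be a real even invariant distribution with $w_0=0$. Then $u=\sum_{k>0}w_k$ is a holomorphic invariant distribution, and $w=2\operatorname{Re}u$. If $w\neq0$, then $u$ is not constant.
\end{lemm}

\begin{proof}
For $k\geq1$, equation \eqref{eq-modes} for $u$ is the same as for $w$, because $u_0=w_0=0$. For $k\leq0$ both of its terms vanish, because $w_1=0$. The other assertions follow from $w_{-k}=\overline{w_k}$ and $u_0=0$.
\end{proof}

\begin{lemm}\label{lemm-lowest}
Let $u$ be a non-constant holomorphic invariant distribution, let $c\in\C$, and let $q$ be the non-zero mode of $u-c$ of lowest degree. Then $|q|$ is a continuous function on $M$ with finitely many zeros, and $\log|q|$ is integrable. Moreover, $M$ is not a sphere.
\end{lemm}

\begin{proof}
Let $k\geq 0$ be the degree of $q$. By \eqref{eq-modes}, $\eta_-q=0$. If $q=he^{ik\theta}$ locally, then \eqref{eq-dbar} says that $he^{k\lambda}dz^k$ is a non-zero holomorphic differential on $M$. This proves the first assertion.

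The same equations show that $u_0$ is a holomorphic function on $M$, hence a constant. Taking $c=u_0$, we get a non-zero holomorphic differential of positive degree, and the sphere has none.
\end{proof}

\subsection{The extension to the disc bundle} The next lemma is due to Bohr, Lefeuvre and Paternain (\cite{BLP}, Corollary 4.3). We include the short proof.

\begin{lemm}\label{lemm-wf}
Let $u$ be a holomorphic invariant distribution. Then $\xi(V)>0$ for every covector $\xi$ in the wave front set of $u$, and $u$ is smooth on $\Con$.
\end{lemm}

\begin{proof}
Use local coordinates $(x,\theta)$ with $V=\partial_\theta$, and write $u=\sum_{k\geq0}h_k(x)e^{ik\theta}$. For cut-off functions $\chi(x)$ and $\psi(\theta)$, the Fourier transform of $\chi\psi u$ at $(\xi',\xi_3)$ is
\[
\sum_{k\geq0}\widehat\psi(\xi_3-k)\,\widehat{\chi h_k}(\xi').
\]
Since $\widehat{\chi h_k}(\xi')$ grows at most polynomially in $(\xi',k)$, this sum decreases rapidly in every cone $\{\xi_3\leq-\delta|\xi'|\}$ with $\delta>0$. Hence $\xi(V)\geq0$ on the wave front set.

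As $u$ is invariant, its wave front set is contained in $\{\xi(X)=0\}$ and is preserved by the flow. If $\xi$ belongs to it, then $\xi_t(V)$ is a non-trivial and non-negative solution of \eqref{eq-jacobi}. The zeros of non-trivial solutions are simple, so this one is positive for all $t$. By Sturm's Separation Theorem, the corresponding geodesic has no conjugate points.
\end{proof}

Let $DM\subset TM$ be the bundle of open unit discs. Integrals over $DM$ are taken with respect to the area of $M$ and the Euclidean area of the fibres.

\begin{lemm}\label{lemm-ext}
Let $u$ be a holomorphic invariant distribution. The formula
\[
F(\zeta v)=\sum_{k\geq0}u_k(v)\zeta^k,\qquad v\in SM,\quad|\zeta|<1,
\]
defines a smooth function on $DM$, holomorphic on each fibre, such that:
\begin{itemize}
\item[$i)$] $F$ extends smoothly to $DM\cup\Con$, with boundary values $u$;
\item[$ii)$] for $0<r<1$, the function $F_r(v)=F(rv)$ on $SM$ satisfies $(r^2\eta_++\eta_-)F_r=0$;
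\item[$iii)$] if $u$ is not constant and $c\in\C$, then $F-c$ vanishes identically on at most finitely many fibres, and $\log|F-c|$ is integrable on $DM$.
\end{itemize}
\end{lemm}

\begin{proof}
We work in a trivialisation $B\times S^1$ of $SM$. The wave front set of $u$ does not meet $\{\xi(V)=0\}$. Therefore, for every $\psi\in C^\infty(S^1)$, the fibre integral $\int u(x,\theta)\psi(\theta)d\theta$ is a smooth function of $x$ (\cite{Hor}, Section 8.2). By the Closed Graph Theorem, this defines a continuous map from $C^\infty(S^1)$ to $C^\infty(B)$. It follows that the modes $u_k$ are smooth and that each of their $C^n$ norms grows at most polynomially in $k$. So the series converges locally with all its derivatives, and there are constants $C$ and $d$ such that
\begin{equation}\label{eq-growth}
|F(rv)|\leq C(1-r)^{-d}.
\end{equation}

Item $ii)$ follows from \eqref{eq-modes}. To prove $i)$, write
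\[
F(x,\zeta)=\frac{1}{2\pi}\int\frac{u(x,\theta)}{1-\zeta e^{-i\theta}}\,d\theta .
\]
Given $(x_0,\theta_0)\in\Con$, shrink $B$ around $x_0$ and choose $\psi(\theta)$ equal to one near $\theta_0$ such that $\psi u$ is smooth on $B\times S^1$. The contribution of $\psi u$ is smooth for $|\zeta|\leq1$, since its Fourier coefficients decay rapidly. The contribution of $(1-\psi)u$ is smooth for $\zeta$ near $e^{i\theta_0}$, since there the test function $(1-\psi)/(1-\zeta e^{-i\theta})$ depends smoothly on $\zeta$.

For $iii)$, let $q$ be as in Lemma \ref{lemm-lowest}, of degree $k$. On the fibre over $x$, the function $(F-c)/\zeta^k$ is holomorphic and has modulus $|q|(x)$ at the origin. This gives the first claim. By subharmonicity, it also shows that the average of $\log|F-c|$ over this fibre is at least $\log|q|(x)-k/2$. The positive part of $\log|F-c|$ is integrable by \eqref{eq-growth}, so the negative part is integrable too.
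\end{proof}

\section{Unique continuation}\label{Sec-3}

Throughout this section, $u$ and $v_0$ are as in Proposition \ref{prop-uc}, and $F$ is the extension of $u$. Notice that $v_0\in\Con$, so $u$ is smooth near $v_0$.

\subsection{A Green formula without boundary terms} Conjugate points allow us to construct a non-negative weight that is orthogonal to all solutions of the Jacobi equation.

\begin{lemm}\label{lemm-weight}
There is a smooth function $a\geq0$, with compact support in $\Con$ and $a(v_0)>0$, such that
\[
\int_{SM}a\,j\,dm=0\quad\text{whenever}\quad j\in C^\infty(\Con)\ \text{ and }\ X^2j+Kj=0.
\]
\end{lemm}

\begin{proof}
For $v$ near $v_0$, let $J_v$ solve the Jacobi equation along the orbit of $v$, with $J_v(0)=0$ and $J_v'(0)=1$. Its first positive zero $\tau(v)$ is simple, so it depends smoothly on $v$. Set
\[
b(v)=-J_v'(\tau(v))>0\quad\text{and}\quad T(v)=\phi_{\tau(v)}(v).
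\]
The Wronskian of $J_v$ and $t\mapsto j(\phi_tv)$ is constant. Evaluating it at $0$ and at $\tau(v)$, we get
\begin{equation}\label{eq-wronskian}
j(v)+b(v)\,j(T(v))=0.
\end{equation}

We claim that $T$ is a local diffeomorphism. Modulo $X$, its differential agrees with that of $\phi_{\tau(v)}$, and $dT(X)=(1+X\tau)X$. Let $H$ be the solution along the orbit of $v$ with $H(0)=1$ and $H'(0)=0$. Then $H(\tau(v))=-1/b(v)$ and $(J_v/H)'=H^{-2}$. For small $t$, the quotient $J_v/H$ takes the same value at the conjugate times $t$ and $t+\tau(\phi_tv)$. Differentiating at $t=0$ gives $1+X\tau=b^{-2}>0$, which proves the claim.

Choose a smooth function $\chi\geq0$, positive at $v_0$ and supported in a small neighbourhood on which $T$ is injective. Define $a$ by
\[
a\,m=\chi\,m+T_*(\chi b\,m).
\]
It is smooth and compactly supported in $\Con$. The desired identity is the integral of \eqref{eq-wronskian} against $\chi\,m$.
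\end{proof}

Extend $a$ to the closed disc bundle by $A(rv)=\varrho(r)a(v)$, where $\varrho\geq0$ is smooth, vanishes for $r\leq1/4$ and equals one for $r\geq1/2$. The support of $A$ is a compact subset of $DM\cup\Con$, where $F$ is smooth. Below, $\Delta A$ denotes the Euclidean Laplacian along the fibres, and $|F'|$ the modulus of the complex derivative along the fibres.

\begin{lemm}\label{lemm-green}
For every smooth function $\Phi:\C\to\R$,
\[
\int_{DM}A\,(\Delta\Phi)(F)\,|F'|^2=\int_{DM}\Phi(F)\,\Delta A.
\]
\end{lemm}

\begin{proof}
On each fibre, $\Delta(\Phi\circ F)=(\Delta\Phi)(F)|F'|^2$, and $\partial_rA=0$ on the boundary. By Green's formula, the difference between the two sides is a constant multiple of
\[
\int_{SM}a\,\partial_r(\Phi\circ F)\,dm.
\]
Consider the one-form $\omega=\Phi_x\,dy-\Phi_y\,dx$ on $\C$, which satisfies $\omega(iz)=d\Phi(z)$ for every tangent vector $z$. The Cauchy-Riemann equation gives $Vu=i\,\partial_rF$ on $\Con$. Hence
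\[
\partial_r(\Phi\circ F)=(u^*\omega)(V)\quad\text{on}\quad\Con.
\]
The one-form $u^*\omega$ is invariant under the flow, because $u$ is. By \eqref{eq-jacobi}, the function $j=(u^*\omega)(V)$ solves $X^2j+Kj=0$. The boundary integral therefore vanishes by Lemma \ref{lemm-weight}.
\end{proof}

\subsection{Proof of Proposition \ref{prop-uc}} Suppose, by contradiction, that $u\neq c$. As $u(v_0)=c$, the distribution $u$ is not constant.

Near $v_0$, the surface $S$ is the image of a section $x\mapsto v(x)$ over a disc $B\subset M$. Choose $B$ and $r_0>0$ so small that $A\geq a_0>0$ on the convex sets
\[
\Omega_x=\{z\in T_xM;\ |z|\leq1,\ |z-v(x)|\leq r_0\},\qquad x\in B.
\]
On $\Omega_x$, the function $F-c$ is holomorphic and smooth up to the boundary. Its derivatives along the unit circle vanish at $v(x)$, so all its derivatives along the fibre vanish there. By Taylor's formula, for every $n$ there is a constant $C_n$, independent of $x$, such that
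\begin{equation}\label{eq-flat}
|F(z)-c|\leq C_n|z-v(x)|^n\quad\text{for all}\quad z\in\Omega_x.
\end{equation}

By Lemma \ref{lemm-ext}, $iii)$, we have $F\neq c$ at some interior point of some $\Omega_x$. Trivialise $TM$ over $B$ by an orthonormal frame. By continuity, there are $\varepsilon>0$, a disc $B'\subset B$ and an interval of angles $I$ with the following property: for all $x\in B'$ and $\vartheta\in I$, the ray $\{v(x)+\rho e^{i\vartheta};\,\rho>0\}$ contains a point of $\Omega_x$ where $|F-c|\geq\varepsilon$. These choices do not depend on $n$.

Set $t_0=\log\varepsilon$. Given $N>0$, choose a smooth function $\kappa:\R\to[0,1]$ that equals one on $[t_0-N,t_0]$ and vanishes outside $[t_0-N-1,t_0+1]$. We will estimate from both sides the integral of $AE$, where
\[
E=\kappa(\log|F-c|)\,\frac{|F'|^2}{|F-c|^2}.
\]

\textit{Upper bound.} Let $\psi$ satisfy $\psi''=\kappa$, $\psi'=0$ near $-\infty$, and $\psi(t_0)=0$. Then $|\psi(t)|\leq(N+2)|t-t_0|$. The function $\Phi(z)=\psi(\log|z-c|)$ is constant near $c$, hence smooth on $\C$, and $(\Delta\Phi)(F)|F'|^2=E$. Lemma \ref{lemm-green} yields
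\begin{equation}\label{eq-upper}
\int_{DM}AE\leq C_*(N+2),\qquad C_*=\int_{DM}|\Delta A|\,\big|\log|F-c|-t_0\big|.
\end{equation}
The constant $C_*$ is finite by Lemma \ref{lemm-ext}, $iii)$. It depends neither on $N$ nor on $n$.

\textit{Lower bound.} Fix $n$, and take $N$ so large that $r_N=(\varepsilon e^{-N}/C_n)^{1/n}$ is smaller than $r_0$. Consider one of the rays above. By \eqref{eq-flat}, $\log|F-c|\leq t_0-N$ for $\rho\leq r_N$. Hence $\log|F-c|$ takes all values in $[t_0-N,t_0]$ on the part of the ray that lies in $\Omega_x$ and has $\rho\geq r_N$. Integrating over this segment and using the Cauchy-Schwarz inequality,
\[
N^2\leq\left(\int\sqrt E\,d\rho\right)^2\leq\log\frac{r_0}{r_N}\int E\,\rho\,d\rho.
\]
We now integrate over $\vartheta\in I$ and $x\in B'$ to obtain
\begin{equation}\label{eq-lower}
\int_{DM}AE\geq a_0\,|I|\,area(B')\,\frac{N^2}{\log(r_0/r_N)}.
\end{equation}

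For fixed $n$, the difference $\log(r_0/r_N)-N/n$ does not depend on $N$. Comparing \eqref{eq-upper} with \eqref{eq-lower}, dividing by $N$ and letting $N\to\infty$, we conclude that
\[
a_0\,|I|\,area(B')\,n\leq C_*.
\]
This is impossible for large $n$, and the proposition is proved.\qed

\section{Invariant manifolds of a horseshoe}\label{Sec-4}

In this section we assume that the geodesic flow has positive topological entropy. Lemma \ref{lemm-orbit} in the Appendix provides a hyperbolic periodic orbit $p$ such that:
\begin{itemize}
\item[$(H1)$] $p$ has a transverse homoclinic orbit;
\item[$(H2)$] each half of the strong unstable curve of a point of $p$ contains a vector whose forward orbit is not asymptotic to a periodic orbit. The same holds for the strong stable curve and backward orbits.
\end{itemize}
The stable and unstable manifolds $W^s$ and $W^u$ of $p$ are smooth, injectively immersed, invariant surfaces in $SM$. We distinguish two cases, according to whether they both meet $\Con$.

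\subsection{Invariant manifolds with conjugate points}

\begin{prop}\label{prop-with}
If both $W^s$ and $W^u$ meet $\Con$, then every holomorphic invariant distribution is constant.
\end{prop}

\begin{proof}
Let $u$ be such a distribution. It is a smooth invariant function on $\Con$. Fix $v'\in W^u\cap\Con$, set $c=u(v')$, and let $v\in W^s\cap\Con$. By the Inclination Lemma (\cite{KatHas}, Section 6.2), the forward images of a short arc through $v$, transverse to $W^s$, accumulate on every point of $W^u$. So there are $v_i\to v$ and times $t_i$ with $\phi_{t_i}(v_i)\to v'$. It follows that $u(v)=c$. Thus $u=c$ on $W^s\cap\Con$.

Consider an orbit in $W^s\cap\Con$. The times at which its geodesic has a later conjugate point form a non-empty open set. The times at which $V$ is tangent to $W^s$ are isolated, by \eqref{eq-jacobi} applied to a conormal of $W^s$. We can therefore choose on this orbit a vector $v_0$ as in Proposition \ref{prop-uc}, and a small compact disc $S_0\subset W^s\cap\Con$ around $v_0$ that is transverse to the fibres.

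By $(H1)$, there is an arc of $W^s$, disjoint from $p$, that crosses $W^u$ transversely. The Inclination Lemma, applied to its backward images, gives discs $S_i\subset W^s$ converging to $S_0$ in the $C^1$ topology. These discs leave every compact subset of $W^s$ in its intrinsic topology. So, for large $i$, they are disjoint from $S_0$. They also lie in $\Con$, and hence $u=c$ on them.

Let $S$ be a smaller disc around $v_0$, in the interior of $S_0$. On the fibre through any point of $S$, the zeros of $u-c$ accumulate at that point. By Rolle's Theorem, the restriction of $u-c$ to the fibre vanishes there to infinite order. Proposition \ref{prop-uc} implies that $u=c$.
\end{proof}

\subsection{Invariant manifolds without conjugate points}

\begin{prop}\label{prop-without}
If $W^s$ or $W^u$ is disjoint from $\Con$, then $\widetilde M$ has a smooth foliation by minimising geodesics, and $M$ is not a torus.
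\end{prop}

\begin{proof}
The map $v\mapsto-v$ preserves $\Con$ and reverses the flow, so we may assume that $W^u\cap\Con=\varnothing$. Let $\sigma(s)$, $s_-<s<s_+$, be a regular parametrisation of the strong unstable curve of a point $\sigma(0)\in p$. Define
\[
\Psi(t,s)=\pi(\phi_t\sigma(s)),\qquad(t,s)\in\R\times(s_-,s_+).
\]
Along each geodesic $\Psi(\cdot,s)$, the field $\partial_s\Psi$ is a non-trivial Jacobi field that tends to zero as $t\to-\infty$. Its tangential part is affine in $t$, so it vanishes. Let $J(t,s)$ be its normal component.

\textit{Step 1: $J$ has no zeros.} Fix $s$ and suppose that $J(t_1)=0$. As there are no conjugate points, we may assume that $J>0$ on $(-\infty,t_1)$. For the same reason, there is a solution $H$ of the Jacobi equation that vanishes at $t_1+1$ and is positive before that time. The Wronskian of $J$ and $H$ is a non-zero constant. So $J/H$ is strictly monotone on $(-\infty,t_1]$, and it must be decreasing. Hence $H\leq CJ$ on $(-\infty,t_1-1]$, and both $J$ and $H$ tend to zero as $t\to-\infty$. Since $K$ is bounded, so do their second derivatives, and therefore their first derivatives. The Wronskian then vanishes, a contradiction.

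Thus $\Psi$ is a local diffeomorphism, and $\Psi^*g=dt^2+J^2ds^2$. Reparametrise $\sigma$ so that $J(0,s)=1$, and choose $\Lambda>0$ with $K\geq-\Lambda^2$. The function $y=\partial_tJ/J$ solves $y'+y^2+K=0$ on the whole line. It satisfies $|y|\leq\Lambda$, for otherwise it would blow up in finite time. Consequently,
\begin{equation}\label{eq-complete}
\Psi^*g\geq dt^2+e^{-2\Lambda|t|}ds^2,
\end{equation}
and the speed $\sqrt{1+y(0,s)^2}$ of $\sigma$ in the Sasaki metric is bounded.

\textit{Step 2: $\Psi$ is the universal covering map.} Let $L$ be twice the period of $p$. Then $\phi_L\sigma(s)=\sigma(h(s))$, where $h$ is an increasing diffeomorphism of $(s_-,s_+)$ with $h^{-n}(s)\to0$ for all $s$. In particular, $0$ is its only fixed point, and $h^n(s)\to s_+$ for all $s>0$.

If $s_+$ were finite, $\sigma(s)$ would have a limit as $s\to s_+$, and this limit would be fixed by $\phi_L$. The forward orbit of every $\sigma(s)$ with $s>0$ would then be asymptotic to a periodic orbit, contrary to $(H2)$. Hence $s_+=+\infty$, and likewise $s_-=-\infty$.

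By \eqref{eq-complete}, the metric $\Psi^*g$ on $\R^2$ is complete. So the local isometry $\Psi$ is a covering map, and we may identify $\widetilde M$ with $\R^2$. The lines $\{s=\text{constant}\}$ foliate $\widetilde M$. They are minimising geodesics, because the function $t$ is $1$-Lipschitz.

\textit{Step 3: $M$ is not a torus.} The map $\Theta(t,s)=(t-L,h(s))$ is a deck transformation, and it translates the geodesic $\ell=\{s=0\}$ by the length $L$. Suppose that the deck group is $\mathbb Z^2$, and let $\delta$ be any of its elements. Since $\delta$ commutes with $\Theta$, the geodesic $\delta\ell$ is also translated by the length $L$ under $\Theta$. Thus $t$ changes by $L$ along every segment of $\delta\ell$ of length $L$. This forces $\delta\ell=\{s=s_1\}$ for some $s_1$, and then $h(s_1)=s_1$. So $\delta\ell=\ell$ for every $\delta$. But $\mathbb Z^2$ cannot act freely and properly discontinuously on a line.
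\end{proof}

\section{Proofs of the main results}\label{Sec-5}

The hypotheses of Theorems \ref{thm-measures} and \ref{thm-distributions} pass to the orientable double cover, and their conclusions descend from it. We therefore assume in both proofs that $M$ is oriented.

\subsection{Proof of Theorem \ref{thm-distributions}} Taking the real or the imaginary part of the difference of the two distributions, we obtain a non-zero real even invariant distribution with zero projection. By Lemma \ref{lemm-half}, there is a non-constant holomorphic invariant distribution. By Lemma \ref{lemm-lowest}, $M$ is not a sphere.

Suppose that the topological entropy is positive. Then Proposition \ref{prop-with} shows that $W^s$ or $W^u$ is disjoint from $\Con$. By Proposition \ref{prop-without}, $\widetilde M$ is foliated by minimising geodesics and $M$ is not a torus.

Suppose now that the topological entropy vanishes. Every metric on a surface of genus at least two has positive topological entropy, by Dinaburg's Theorem \cite{Din}. So $M$ is a torus. Glasmachers and Knieper \cite{GlaKni} proved that the universal cover of a Riemannian two-torus with zero topological entropy is foliated by minimising geodesics, even with any prescribed rotation number. This finishes the proof.\qed

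\subsection{Proof of Theorem \ref{thm-measures}} Let $\mu\neq m$ be an even invariant probability measure with uniform projection. Item $i)$ follows from Theorem \ref{thm-distributions}.

For item $ii)$, we combine Han's construction with the following theorem of Pesin \cite{Pes}: if a smooth flow without zeros on a closed three-manifold preserves a smooth volume and has positive entropy with respect to it, then it is ergodic on some invariant set of positive volume.

By Lemma \ref{lemm-half}, $\mu=1+2\operatorname{Re}u$, where $u$ is a non-constant holomorphic invariant distribution with $u_0=0$. Let $F$ be its extension. The function $1+2\operatorname{Re}F$ is the Poisson integral of $\mu$ along the fibres, so it is non-negative. Hence
\[
G=\frac{F}{1+F}
\]
is smooth on $DM$, holomorphic on each fibre, zero on the zero section, and bounded by one in modulus.

The operator $r^2\eta_++\eta_-$ is a complex vector field. By Lemma \ref{lemm-ext}, $ii)$, and the chain rule, it annihilates $G_r(v)=G(rv)$. By Fatou's Theorem, $G_r$ converges almost everywhere and boundedly to a function $f$ as $r\to1$. Passing to the limit, $Xf=0$ in the sense of distributions. So $f$ is invariant.

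If the entropy of $m$ were positive, $f$ would be constant on a set of positive measure, by Pesin's Theorem. By Fubini's Theorem, this set meets infinitely many fibres in sets of positive length. A bounded holomorphic function on the disc whose boundary values are constant on a set of positive length is constant. Thus $G$ is constant on each of these fibres, and equal to its value $0$ at the origin. Then $F$ vanishes identically on infinitely many fibres, which contradicts Lemma \ref{lemm-ext}, $iii)$.\qed

\subsection{Proof of Corollary \ref{cor-equi}} Every semiclassical measure of the sequence $\varphi_j$ is an invariant probability measure whose projection is a weak limit of $\varphi_j^2\,dA_g$ (see \cite{Zwo}). It is even, because the $\varphi_j$ are real. By Theorem \ref{thm-measures}, it equals $m$.

For $b)$, regard the averages in the statement as invariant probability measures, and symmetrise them under $v\mapsto-v$. Every weak limit of the resulting sequence is even, is invariant and has uniform projection. So the sequence converges to $m$. Symmetrisation does not change the integrals of even functions, and the result follows.\qed

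\section*{Appendix}
\renewcommand{\thesubsection}{\Alph{subsection}}
\setcounter{subsection}{0}

\subsection{The choice of the periodic orbit} We use Katok's Theorem: a smooth flow without zeros on a closed three-manifold, with positive topological entropy, has a hyperbolic periodic orbit with a transverse homoclinic orbit (see \cite{Kat}, and \cite{LiaYou} for flows).

\begin{lemm}\label{lemm-orbit}
If the geodesic flow has positive topological entropy, then it has a hyperbolic periodic orbit satisfying $(H1)$ and $(H2)$.
\end{lemm}

\begin{proof}
By Katok's Theorem and the Smale-Birkhoff Theorem (\cite{KatHas}, Section 6.5), an iterate of a local return map has a horseshoe. Passing to a further iterate, we obtain a rectangle containing at least five disjoint strips that run across it in the stable direction, and whose images run across it in the unstable direction. The points that never leave the strips are coded by a full shift.

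At most two strips are outermost, and at most two have an outermost image. Choose a strip of neither kind. Let $i$ be its symbol, and let $p$ be the orbit of the point with constant itinerary $i$.

The local unstable segment of this point crosses another strip on each of its two sides. So each side contains points with past $\dots iii$, a present symbol different from $i$, and any prescribed future. The future $iii\dots$ gives a transverse homoclinic orbit. A future that is not eventually periodic gives an orbit that is not asymptotic to a periodic one. Sliding along the flow identifies the two sides of the segment with arcs in the two halves of the strong unstable curve. The same argument, applied to the images of the strips, deals with the strong stable curve.
\end{proof}

\subsection{Tori of revolution} Consider a metric $dx^2+\rho(x)^2dy^2$ on $\R^2/\mathbb Z^2$, and let $\rho_0=\min\rho$. If $\theta$ is the angle between a unit vector and $\partial_y$, the Clairaut integral is $P=\rho\cos\theta$. Let $Z$ be the inverse of the map $\zeta\mapsto\frac{\rho_0}{2}(\zeta+\zeta^{-1})$. It sends the complement of $[-\rho_0,\rho_0]$ in the Riemann sphere onto the unit disc. For each $x$, the function
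\[
\zeta\mapsto Z\left(\tfrac{\rho(x)}{2}(\zeta+\zeta^{-1})\right)^2
\]
is holomorphic on the unit disc, is bounded by one in modulus, and vanishes at the origin. The real part of its boundary value at $e^{i\theta}$ is $f(P)$, where
\[
f(P)=\begin{cases}2P^2/\rho_0^2-1&\text{if } |P|\leq\rho_0,\\[2pt]
\big(|P|-\sqrt{P^2-\rho_0^2}\big)^2/\rho_0^2&\text{if } |P|\geq\rho_0.\end{cases}
\]
Thus $f(P)$ has zero average on every fibre, and $(1+f(P))\,m$ is an even invariant probability measure with uniform projection that is different from $m$.

\end{document}
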